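\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\def\R{\mathbb{R}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nonconvex translators and shrinkers]{Nonconvex translators and shrinkers for anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

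\begin{abstract}
We show that mean convex solitons of the anisotropic mean curvature flow need not be convex. For every $N\ge3$, and for explicit analytic and uniformly convex norms on $\R^{N+1}$ with the natural mobility, we construct nonconvex entire graphical translators. Some of them have two tips: they attain their minimum at two distinct points and have disconnected sublevel sets. At infinity their level sets are modelled on closed mean convex shrinkers in $\R^N$ with a prescribed number of necks. These shrinkers show that the convexity theorems of Huisken--Sinestrari and White fail for smooth anisotropies, already for surfaces in $\R^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\phi$ and $\psi$ be norms on $\R^{N+1}$, called the surface tension and the mobility. A family of sets moves by anisotropic mean curvature if its boundary has outer normal velocity
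\begin{equation}\label{mcf}
V=-\psi(\nu)H_\phi,\qquad H_\phi=\div_\tau\big(\nabla\phi(\nu)\big),
\end{equation}
where $\nu$ is the outer unit normal. The mobility $\psi=\phi$ is called natural. When both norms are Euclidean, \eqref{mcf} is the usual mean curvature flow. We ask whether positivity of the curvature forces the following solitons to be convex.

\begin{definition}
An \emph{entire translator} is a smooth function $u:\R^N\to\R$ such that the subgraphs of $u+t$ solve \eqref{mcf}. Its epigraph automatically has $H_\phi>0$.

A \emph{mean convex shrinker} for two norms $\phi_0,\psi_0$ on $\R^N$ is a smooth, closed, connected and embedded hypersurface $\Sigma\subset\R^N$ with
\begin{equation}\label{shr}
\psi_0(\nu)H_{\phi_0}=x\cdot\nu>0 .
\end{equation}
The hypersurfaces $\sqrt{-2t}\,\Sigma$, $t<0$, then solve the corresponding flow in $\R^N$.
\end{definition}

In the isotropic case, results of this kind are the basis of the theory of mean convex singularities. Huisken \cite{Hu} proved that a mean convex shrinker is a round sphere. Huisken and Sinestrari \cite{HS} and White \cite{Wh} proved that a closed mean convex hypersurface becomes asymptotically convex where its curvature blows up. For surfaces in $\R^3$ this remains true for every parabolic flow whose speed is a positive, one-homogeneous function of the principal curvatures \cite{ALM}. Entire translators in $\R^3$ are convex by a theorem of Spruck and Xiao \cite{SX}, and hence, by Wang \cite{Wa}, they coincide with the bowl soliton of \cite{AW,CSS}; see \cite{HIMW} for all complete graphs. For $N\ge3$ Wang found entire translators which are not radial, but these are still convex. Nonconvex ones were obtained for $N\ge8$ by D\'avila, del Pino and Wei \cite{DPW}, who perturbed the minimal graph of Bombieri, De Giorgi and Giusti.

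Graphical translators for \eqref{mcf} were studied by Cesaroni, Kr\"oner and Novaga \cite{CKN}. They constructed grim reapers and, for cylindrical norms, convex bowl solitons whose level sets are dilates of a section of the Wulff shape. One might expect the convexity theory to extend to \eqref{mcf}, at least in the dimensions where the anisotropic Bernstein theorem holds. These are $N\le3$, by \cite{Je,Si77,MY}.

We show that it does not. Let $N\ge3$ and $k\ge1$. Our results hold for all smooth, elliptic and axially symmetric norms whose horizontal Wulff shape is close to a double cone, under a mild condition on the mobility; see \eqref{reg}, \eqref{close} and \eqref{sym}. An example is
\begin{equation}\label{example}
\phi=\psi=\Big(|p'|^{2j}+s^{2j}+2^{-j}\big(|p'|^2+s^2+t^2\big)^j\Big)^{\frac1{2j}},\qquad (p',s,t)\in\R^{N-1}\times\R\times\R,
\end{equation}
with $j$ a large integer depending on $N$ and $k$. For such norms we prove the following.
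\begin{enumerate}
\item There is a mean convex shrinker in $\R^N$, for the norms $\phi(\cdot,0)$ and $\psi(\cdot,0)$, with exactly $k$ necks (Theorem \ref{thmshr}). Hence the convexity estimate fails for mean convex anisotropic flows of surfaces in $\R^3$ (Corollary \ref{corHS}).
\item There is a $2k$-parameter family of nonconvex entire translators in $\R^{N+1}$, whose level sets are asymptotic to this shrinker (Theorem \ref{thmnonconvex}).
\item There are entire translators with two distinct minimum points and a disconnected sublevel set (Theorem \ref{thmtips}).
\end{enumerate}
The same phenomena occur with the Euclidean mobility, for a suitable $\phi$ (Remark \ref{remmob}). To our knowledge, no nonconvex entire translator was known for $N<8$, for any choice of the norms. Nonconvex shrinkers were known for crystalline flows, namely curves for a non-even anisotropy \cite{IUYY} and surfaces of positive genus \cite{Po}. They are not mean convex, since a mean convex shrinker is star-shaped, and is convex if it is a curve. For the latter reason $N=3$ is the lowest possible dimension in (1). We do not discuss translators with $N=2$, and we make no claim about generic singularities.

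In Section \ref{secshr} we find the shrinkers by a shooting method, in the tradition of \cite{An}, starting from polygonal profiles which can be computed explicitly. In Section \ref{secbowl} we show by barriers that every mean convex shrinker is the asymptotic shape of an entire translator. The idea of building translators on a shrinker, with slowly growing Jacobi fields as parameters, appears in the work of Choi, Choi and Kim \cite{CCK} on flows by powers of the Gauss curvature, and of Sun and Wang \cite{SW} on the isotropic flow. In Section \ref{sectips} we send one parameter to infinity and show that the tip must split. This uses a quantitative form of Rad\'o's nodal argument, which was applied to translators in \cite{HIMW}.

\section{Definitions and preliminary results}

Let $N\ge2$. Whenever we deal with translators we assume that
\begin{equation}\label{reg}
\begin{gathered}
\phi,\psi\in C^\infty(\R^{N+1}\setminus\{0\})\text{ are norms},\qquad \phi^2\text{ is uniformly convex},\\
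\phi\text{ and }\psi\text{ are even in the last variable},
\end{gathered}
\end{equation}
and we set $\phi_0=\phi(\cdot,0)$ and $\psi_0=\psi(\cdot,0)$. The matrix
\[
\cA(p,t)=\psi(p,t)D^2_p\phi(p,t),\qquad (p,t)\in(\R^N\times\R)\setminus\{0\},
\]
is smooth, homogeneous of degree $0$, and even in $p$ and in $t$. Let $a=\cA(\cdot,1)$ and $a_0=\cA(\cdot,0)$. A function $u$ is a translator if and only if
\begin{equation}\label{trans}
Q[u]:=a(Du):D^2u=1 .
\end{equation}

\begin{lemma}\label{lema}
The matrix $a(p)$ is positive definite. For $p\ne0$ we have $a_0(p)p=0$, and $a_0(p)$ is positive definite on $p^\perp$. Moreover
\begin{gather}
|a(p)|\le C,\qquad \tr a(p)\ge 1/C,\qquad a(p)p\cdot p\le C\min\{1,|p|^2\},\label{a1}\\
|a(qp)-a(p)|\le C\min\{1,|1-q^{-2}|\,|p|^{-2}\}\qquad\text{for }q>0,\label{a2}\\
a(p)=a_0(p)+a_2(p)+O(|p|^{-4})\qquad\text{as }|p|\to\infty,\label{a3}
\end{gather}
where $a_2$ is smooth away from $0$ and homogeneous of degree $-2$.
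\end{lemma}

\begin{proof}
The Hessian $D^2\phi(p,t)$ is nonnegative and its kernel is spanned by $(p,t)$. This gives the first assertions. It also shows that $\tr\cA>0$ on the unit sphere, since $N\ge2$, and that $a(p)p\cdot p=(\psi\,\phi_{tt})(p,1)$. Now \eqref{a1} follows by homogeneity. Finally, $a(p)=\cA(p/|p|,1/|p|)$ and $\cA$ is even in $t$. Hence $|\partial_t\cA(e,t)|\le C|t|$ for $|e|=1$, which gives \eqref{a2}, and \eqref{a3} is a Taylor expansion in $t$.
\end{proof}

If $Q[u]\le Q[v]$, then $u-v$ is a supersolution of a linear elliptic equation with locally bounded coefficients and no term of order zero. In particular, the difference of two translators satisfies the maximum and minimum principles on bounded open sets.

The next estimate is of a classical type \cite{LU,Si76}. We include a proof, because we need it with only a lower bound on $u$.

\begin{lemma}\label{lemgrad}
There is a nondecreasing function $\Gamma$ such that every smooth solution $u\ge0$ of \eqref{trans} in $B_1(x_0)$ satisfies $|Du(x_0)|\le\Gamma(u(x_0))$.
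\end{lemma}

\begin{proof}
Let $x_0=0$ and $u(0)\le T$. With $\Phi(p)=\phi(p,1)$ and $b(p)=1/\psi(p,1)$, the equation reads $\div D\Phi(Du)=b(Du)$. Let $M$ be the graph of $u$, $A$ its second fundamental form and $\nabla$ its tangential gradient. Set
\[
W=\Phi(Du),\qquad d\mu=W\,dx,\qquad B=W D^2\Phi(Du),\qquad w=1+\log\big(W/\Phi(0)\big)\ge1 .
\]
Then $\mu$ is comparable to the area measure of $M$, and $BD\zeta\cdot D\zeta$ is comparable to $|\nabla\zeta|^2$. We also have $|D\zeta|\le CW|\nabla\zeta|$, $|D\Phi|+b\le C$ and $|Db(Du)|\le CW^{-2}$.

Differentiating the equation and multiplying by $D\Phi(Du)$, we get
\[
\div(D^2\Phi\,DW)=\tr\big((D^2\Phi\,D^2u)^2\big)+Db\cdot DW .
\]
The trace is at least $c|A|^2$. Therefore
\begin{equation}\label{jac}
\frac1W\div(WB\,Dw)=\tr\big((D^2\Phi\,D^2u)^2\big)+BDw\cdot Dw+W\,Db\cdot Dw\ge c|A|^2+c|\nabla w|^2-C .
\end{equation}
Testing with $\zeta^2$, for $\zeta$ Lipschitz with compact support, gives
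\begin{equation}\label{stab}
\int\big(|A|^2+|\nabla w|^2\big)\zeta^2d\mu\le C\int\big(|\nabla\zeta|^2+\zeta^2\big)d\mu .
\end{equation}
The Michael--Simon inequality \cite{MS} states that $\|f\|_{L^{N/(N-1)}(M)}\le C\int_M(|\nabla f|+|A||f|)$ for $f$ with compact support. Taking $f=\zeta^2$ and using \eqref{stab}, we get
\[
\|\zeta\|^2_{L^{2N/(N-1)}(\mu)}\le C\int\big(|\nabla\zeta|^2+\zeta^2\big)d\mu .
\]
By \eqref{jac} we have $\div(WBDw)\ge-CWw$. So Moser's iteration, with cutoff functions on balls of $\R^{N+1}$ centred at $(0,u(0))$, yields
\begin{equation}\label{moser}
w(0)\le C\int_{B_{1/4}\cap\{u<T+2\}}w\,d\mu .
\end{equation}

It remains to bound this integral. By convexity, $W\le D\Phi(Du)\cdot Du+\Phi(0)$. Testing the equation with $(T+3-u)_+\zeta$, where $\zeta$ is a cutoff function in $B_1$, we find $\mu(B_{3/4}\cap\{u<T+3\})\le C(T)$. Then \eqref{stab} gives $\int_O|\nabla w|^2d\mu\le C(T)$ on $O=B_{1/2}\cap\{u<T+2\}$. Finally we test the equation with $(T+2-u)_+\zeta w$, where $\zeta$ is a cutoff function in $B_{1/2}$ equal to $1$ in $B_{1/4}$. Since $w\le CW$, we obtain
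\[
\int_O\zeta w\,d\mu\le C(T)\int_O(w+|Dw|)\,dx\le C(T)\int_O(1+|\nabla w|)\,d\mu\le C(T).\qedhere
\]
\end{proof}

Once the gradient is bounded, the equation is uniformly elliptic, and interior estimates of every order follow \cite[Chapters 6 and 13]{GT}.

\section{Shrinkers with necks}\label{secshr}

In this section $N\ge3$ and $m=N-1$. We write $x=(x',y)\in\R^m\times\R$ and $r=|x'|$. We consider norms on $\R^N$ of the form
\[
\phi_0(p',s)=F(|p'|,s),\qquad \psi_0(p',s)=G(|p'|,s),
\]
where $F$ and $G$ are even in each variable. We assume that $\phi_0,\psi_0$ are smooth away from the origin, that $\phi_0^2$ is uniformly convex, and that
\begin{equation}\label{close}
\begin{aligned}
(1-\epsilon)\max\{|p'|,|s|\}&\le\phi_0(p',s)\le(1+\epsilon)\max\{|p'|,|s|\},\\
(1-\epsilon)|p'|&\le\psi_0(p',s)\le(1+\epsilon)\max\{|p'|,|s|\}.
\end{aligned}
\end{equation}
The Wulff shape of $\max\{|p'|,|s|\}$ is the double cone $\{r+|y|\le1\}$. The norm \eqref{example} satisfies \eqref{reg}, since it is a root of a homogeneous polynomial whose Hessian is positive definite away from $0$. Its horizontal restriction satisfies \eqref{close} with $\epsilon=3^{1/(2j)}-1$.

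Let $f(p)=F(1,p)$ and $g(p)=G(1,p)$. For a hypersurface $\{r=\rho(y)\}$, put $\eta=f'(\rho')$ and $n=f(\rho')-\rho'f'(\rho')$. Then $H_{\phi_0}=(m-1)n/\rho-\eta'$. Let $P$ be the inverse function of $f'$, so that $n=n(\eta)=f(P(\eta))-\eta P(\eta)$. The equation in \eqref{shr} becomes
\begin{equation}\label{ode}
\rho'=P(\eta),\qquad \eta'=\frac{(m-1)\,n(\eta)}{\rho}-\frac{\rho-yP(\eta)}{g(P(\eta))} .
\end{equation}

Near the lower pole $(0,-h)$ we write the hypersurface as $y=Y(r)$, and put $\sigma=Y'$. Then $n=F_1(\sigma,1)$, where $F_1$ is the derivative in the first variable, and we denote the inverse relation by $\sigma=S(n)$. The equation becomes
\begin{equation}\label{cap}
n(r)=r^{1-m}\int_0^r\tau^{m-1}\,\frac{\tau\sigma-Y}{G(\sigma,1)}\,d\tau,\qquad Y(r)=-h+\int_0^r\sigma\,d\tau,\qquad \sigma=S(n).
\end{equation}
For $h>0$, the contraction principle gives a unique solution of \eqref{cap} for small $r$, which depends continuously on $h$. It satisfies $Y\in C^2$, $Y'(0)=0$ and $Y''(0)>0$. Hence $Y(|x'|)$ is a $C^2$ solution of a smooth elliptic equation, and so it is smooth. We call it the \emph{cap} of height $h$.

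Derivatives of converging convex functions converge wherever the limit is differentiable. So for every $\delta>0$, as $\epsilon\to0$, we have uniformly
\begin{equation}\label{limits}
\begin{aligned}
&|P(\eta)|\le1+o(1),\quad n(\eta)=1-|\eta|+o(1),\quad g(P(\eta))=1+o(1)&&\text{for }|\eta|\le1-\delta,\\
&P(\eta)=\sgn\eta+o(1)&&\text{for }\delta\le|\eta|\le1-\delta,\\
&S(n)=1+o(1)&&\text{for }\delta\le n\le1-\delta .
\end{aligned}
\end{equation}
The limit of \eqref{ode} is thus
\begin{equation}\label{limode}
\rho'=\sgn\eta,\qquad \eta'=\frac{(m-1)(1-|\eta|)}{\rho}-(\rho-y\sgn\eta).
\end{equation}

We solve \eqref{limode} explicitly. For $b>0$ let $\Theta_b(\rho)=\rho^{m-1}-b\rho^m/m$. This function vanishes at $0$ and at $m/b$, increases on $(0,(m-1)/b)$ and decreases afterwards. For $\rho\in(0,m/b)$, let $T_b(\rho)$ be the other point of this interval where $\Theta_b$ takes the value $\Theta_b(\rho)$; the maximum point is left fixed. On an interval where $\eta\neq0$, the quantities
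\[
b=\rho-y\sgn\eta\qquad\text{and}\qquad \rho^{m-1}|\eta|-\Theta_b(\rho)
\]
are constant along \eqref{limode}. Starting from the solution $\rho=y+h$, $\eta=1-h\rho/m$, we are led to a polygon with vertices $(r_j,y_j)$ defined by
\begin{equation}\label{rec}
\begin{gathered}
b_0=h,\qquad r_1=m/h,\qquad y_1=r_1-h,\\
b_j=b_{j-1}+2(-1)^{j-1}y_j,\qquad r_{j+1}=T_{b_j}(r_j),\qquad y_{j+1}=y_j+|r_{j+1}-r_j| .
\end{gathered}
\end{equation}
Set
\[
e_j^-=(-1)^{j-1}(b_{j-1}r_j-m+1),\qquad e_j^+=(-1)^{j-1}(b_jr_j-m+1)=e_j^-+2r_jy_j .
\]
We say that $h>0$ is \emph{$k$-admissible} if $y_j<0$ and $e_j^+>0$ for $j=1,\dots,k$.

In this case \eqref{rec} is well defined up to $(r_{k+1},y_{k+1})$. Indeed, $b_0r_1=m$, and inductively $0<b_{j-1}r_j\le m$. For odd $j\le k$ we get $m-1<b_jr_j<b_{j-1}r_j\le m$, and for even $j\le k$ we get $0<b_{j-1}r_j<b_jr_j<m-1$. Thus $r_{j+1}$ is defined, and it lies on the other side of $(m-1)/b_j$ from $r_j$. This means that $e_{j+1}^->0$. On $(y_j,y_{j+1})$ the functions
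\[
\rho=b_j+(-1)^jy,\qquad \eta=(-1)^j\rho^{1-m}\big(\Theta_{b_j}(\rho)-\Theta_{b_j}(r_j)\big)
\]
solve \eqref{limode} and satisfy $0<(-1)^j\eta<1$, and $\eta$ vanishes at both endpoints. We call $(\rho,\eta)$ the \emph{polygonal solution}.

\begin{lemma}\label{lempoly}
For every $k\ge1$ there is an interval $I=[h_-,h_+]$ of $k$-admissible values such that $e_{k+1}^+>0$ and $b_{k+1}>0$ on $I$, and $y_{k+1}(h_-)>0>y_{k+1}(h_+)$.
\end{lemma}

\begin{proof}
We claim that there is a bounded open interval of $k$-admissible values with two properties. Near its left endpoint, $y_{k+1}>0$. At its right endpoint, $e_{k+1}^-\to0$, while $r_{k+1}$ has a positive limit and $y_{k+1}$ has a negative limit.

For $k=1$ we have $e_1^+=1+2m(m/h^2-1)$, and we take the interval between $\sqrt m$ and the zero of $e_1^+$. As $h\downarrow\sqrt m$ we have $y_1\to0$ and $b_1r_1\to m$, so $r_2\to0$ and $y_2\to\sqrt m$. At the right endpoint $b_1r_1\to m-1$, so $r_2-r_1\to0$, $y_2-y_1\to0$ and $e_2^-\to0$.

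Assume the claim for $k$, and let $h_0$ be the largest zero of $y_{k+1}$ in the interval. The function $e_{k+1}^+=e_{k+1}^-+2r_{k+1}y_{k+1}$ is positive at $h_0$ and negative near the right endpoint. Let $h_1$ be its first zero after $h_0$. The values in $(h_0,h_1)$ are $(k+1)$-admissible. As $h\downarrow h_0$, $y_{k+2}$ tends to the value at $h_0$ of $|T_{b_k}(r_{k+1})-r_{k+1}|$, which is positive. As $h\uparrow h_1$ we have $b_{k+1}r_{k+1}\to m-1$. Hence $e_{k+2}^-\to0$, and $(r_{k+2},y_{k+2})$ tends to the value of $(r_{k+1},y_{k+1})$ at $h_1$. This proves the claim.

Now take a compact subinterval on which $y_{k+1}$ passes from a positive to a negative value. There $e_{k+1}^-/r_{k+1}$ and $b_k$ are bounded below by a positive constant. For small $\delta>0$, it suffices to take for $I$ a further subinterval on which $y_{k+1}$ passes from $\delta$ to $-\delta$ without leaving $[-\delta,\delta]$.
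\end{proof}

\begin{lemma}\label{lemconv}
Let $I$ be as in Lemma \ref{lempoly} and let $\delta>0$. If $\epsilon$ is small enough, then for every $h\in I$ the cap of height $h$ continues as a solution of \eqref{ode}, with $\rho>0$ and $x\cdot\nu>0$, beyond the $(k+1)$-th zero $y^*(h)$ of $\rho'$. The first $k+1$ zeros of $\rho'$ are simple, and $|y^*(h)-y_{k+1}(h)|<\delta$.
\end{lemma}

\begin{proof}
By compactness of $I$, it is enough to consider a sequence of norms with $\epsilon\to0$ and a sequence of heights converging to some $h\in I$.

We first follow the cap. Let $r_0=m/(2h)$, and note that $r_0<h/2$ because $y_1<0$. Let $(0,R)\subset(0,r_0)$ be the maximal interval on which the solution of \eqref{cap} exists and $0<n<3/4$. On it $0<\sigma\le1+o(1)$, so eventually $Y\le-h/3$ and $G(\sigma,1)\le2$. Hence $x\cdot\nu>0$ and $n\ge hr/(6m)$. By \eqref{limits} it follows that $Y=r-h+o(1)$.

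Fix $\theta>0$. Wherever $n\ge\theta$, the quotient in \eqref{cap} equals $h+o(1)$. Integrating from the last point where $n\le\theta$, we get $n\le\theta+hr/m+o(1)$. The quotient is positive, and it equals $h+o(1)$ for $r\ge 6m\theta/h$, so we also get $n\ge hr/m-C\theta-o(1)$. Thus $n=hr/m+o(1)$ uniformly on $(0,R)$. Since $hr_0/m=1/2$, the solution eventually reaches $r_0$. There $(y,\rho,\eta)$ converges to $(r_0-h,r_0,1/2)$, which is a point of the polygonal solution.

From this point on we use \eqref{ode}. For $1\le j\le k+1$, the affine function $p\mapsto(m-1)/r_j-(r_j-y_jp)$ takes at the endpoints of $[-1,1]$ the values $(-1)^je_j^\pm/r_j$. Both $e_j^+$ and $e_j^-$ are positive. By \eqref{limits}, there are $c>0$ and a fixed neighbourhood of $(y,\rho,\eta)=(y_j,r_j,0)$ in which eventually
\begin{equation}\label{transv}
(-1)^j\eta'\ge c .
\end{equation}

Extend the polygonal solution slightly beyond $y_{k+1}$ by solving \eqref{limode} with $\sgn\eta=(-1)^{k+1}$. From $y=r_0-h$ on, it stays in a compact subset of $\{\rho>0,\ |\eta|<1\}$. The solutions of \eqref{ode} are equi-Lipschitz as long as they remain in a small neighbourhood of this set. Any uniform limit solves \eqref{limode} where $\eta\neq0$, and satisfies \eqref{transv} almost everywhere near the vertices. So the limit agrees with the polygonal solution up to $y_1$, and crosses $\eta=0$ immediately there. It then solves the smooth system of the next side, with the same initial data as the polygonal solution, and so on. Therefore the solutions eventually remain in the neighbourhood, and converge uniformly to the polygonal solution.

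By \eqref{transv}, $\eta$ has exactly one zero near each $y_j$. This zero is simple, and there are no others. Finally, $\rho-yP(\eta)$ converges to $b_j>0$ on the sides. Near the $j$-th vertex it is bounded below by $\min\{b_{j-1},b_j\}$, up to a small error. Hence $x\cdot\nu>0$.
\end{proof}

\begin{theorem}\label{thmshr}
For every $N\ge3$ and $k\ge1$ there is $\epsilon>0$ such that, if \eqref{close} holds, there exists a mean convex shrinker
\[
\Sigma=\{(x',y):\ |x'|=\rho(y),\ |y|\le h\}
\]
with exactly $k$ necks. More precisely, $\rho$ is even, it is positive on $(-h,h)$, and it has exactly $2k+1$ critical points there. They are all nondegenerate, and $k$ of them are local minima. Moreover, the radial component of the normal satisfies $\nu_r\ge cr$ on $\Sigma$ for some $c>0$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lemconv} with $\delta<\min|y_{k+1}(h_\pm)|$. Since the zeros of $\rho'$ are simple, $y^*$ is continuous on $I$. It changes sign, so $y^*(h)=0$ for some $h$. For this $h$ we have $\rho'(0)=0$. The system \eqref{ode} is invariant under $(y,\eta)\mapsto(-y,-\eta)$, so even reflection produces a smooth closed shrinker. The critical points of $\rho$ are alternately maxima and minima, and the first is a maximum. The last assertion follows from $Y''(0)>0$ and from the fact that $\nu_r>0$ away from the poles.
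\end{proof}

\begin{corollary}\label{corHS}
For every $N\ge3$ there are an analytic uniformly convex norm $\phi_0$ on $\R^N$ and a smooth flow of embedded spheres by $V=-\phi_0(\nu)H_{\phi_0}$, with $H_{\phi_0}>0$, whose blow-up at the singular point is not convex. If $\kappa_{\min}$ denotes the least principal curvature, then for small $\delta>0$ there is no constant $C$ such that $\kappa_{\min}\ge-\delta H_{\phi_0}-C$ along the flow.
\end{corollary}

\begin{proof}
Take the horizontal restriction of \eqref{example} and the flow $\sqrt{-2t}\,\Sigma$, $-1\le t<0$. At a neck, $\kappa_{\min}/H_{\phi_0}$ is a negative constant, and $H_{\phi_0}\to\infty$ as $t\to0$.
\end{proof}

\begin{remark}
For $N=3$ and $k=1$ the polygonal profile is explicit. Here $T_b(\rho)=2/b-\rho$, and the condition $y_2=0$ reads $r_2(r_1+r_2)=2$ with $r_2=2r_1-2/r_1$. Thus
\[
r_1^2=1+\frac1{\sqrt3},\qquad r_2^2=2-\frac2{\sqrt3}.
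\]
The corresponding body is the union of two overlapping copies of the crystalline Wulff shape $\{r+|y|\le r_1\}$, centred at $y=\pm(r_1-r_2)$.
\end{remark}

\section{Bowl solitons asymptotic to a shrinker}\label{secbowl}

In this section we assume \eqref{reg}, and $N\ge2$ unless stated otherwise. We first show that an approximate solution near infinity determines an entire translator. The uniformity of the constants will be needed in Section \ref{sectips}.

\begin{lemma}\label{lembar}
Given $\gamma\in(0,1]$ and $\Lambda\ge1$, there are $s_*\ge1$ and $C$ with the following property. Let $s_0\ge s_*$, and let $U:\R^N\to\R$ be continuous, with $U\to+\infty$ at infinity and $\{U\le2s_0\}\subset B_{\Lambda\sqrt{s_0}}$. Assume that $U$ is smooth near $\{U\ge s_0\}$, and that on this set
\[
\Lambda^{-1}U\le|DU|^2\le\Lambda U,\qquad |D^2U|\le\Lambda,\qquad |Q[U]-1|\le\frac1{10}\Big(\frac{s_0}U\Big)^{1+\gamma}.
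\]
Then there is a unique entire translator $u$ such that $u-U\to0$ at infinity, and
\[
|u-U|\le Cs_0(s_0/U)^\gamma\qquad\text{in }\{U\ge2s_0\}.
\]
\end{lemma}

\begin{proof}
Uniqueness follows from the maximum principle. For the existence, write $s=U(x)\ge s_0$ and $\omega=(s_0/s)^{1+\gamma}\in(0,1]$. If $g$ is a function of $s$ with $q=g'>0$, then
\[
Q[g(U)]=q\,a(qDU):D^2U+q'\,a(qDU)DU\cdot DU .
\]
So \eqref{a1} and \eqref{a2} give
\begin{equation}\label{comp}
\big|Q[g(U)]-q\,Q[U]\big|\le Cq\min\Big\{1,\frac{|1-q^{-2}|}s\Big\}+C|q'|\min\{s,q^{-2}\}.
\end{equation}

\emph{A supersolution.} Take $q=(1-\omega)^2$ and $g_+(s)=s+\int_s^\infty(1-q)$. Then $\omega\le1-q\le2\omega$ and $|q'|\le4\omega\sqrt q/s$. The first term on the right of \eqref{comp} is at most $C\omega/s$ if $\omega\le1/2$, and at most $Cs^{-1/2}\le2C\omega s^{-1/2}$ otherwise. The second is at most $C\omega\sqrt q\,(sq^2)^{-1/4}=C\omega s^{-1/4}$. Thus, for $s_*$ large,
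\[
Q[g_+(U)]\le1-\omega+\frac\omega{10}+C\omega s^{-1/4}<1\qquad\text{in }\{U>s_0\}.
\]
Since $q(s_0)=q'(s_0)=0$, the function $u_+=g_+(\max\{U,s_0\})$ is of class $C^2$, and $Q[u_+]<1$ in $\R^N$.

\emph{A subsolution.} Take $q=1+M\omega$ with $M\ge1$, and $g_-(s)=s-M\gamma^{-1}s_0(s_0/s)^\gamma$. The right side of \eqref{comp} is at most $CM\omega/s$, with $C$ independent of $M$. So, for $s_*$ large,
\[
Q[g_-(U)]\ge(1+M\omega)\Big(1-\frac\omega{10}\Big)-\frac{CM\omega}s>1 .
\]
By \eqref{a1} there is $K>0$ such that $w=K|x|^2+g_-(s_0)+s_0$ satisfies $Q[w]>1$. Fix $M>2(1+K\Lambda^2)$. Since $g_-(2s_0)-g_-(s_0)\ge Ms_0/2$, we have $w>g_-(U)$ on $\{U=s_0\}$ and $w<g_-(U)$ on $\{U=2s_0\}$. Define
\[
u_-=\begin{cases}w&\text{in }\{U\le s_0\},\\ \max\{w,g_-(U)\}&\text{in }\{s_0\le U\le2s_0\},\\ g_-(U)&\text{in }\{U\ge2s_0\}.\end{cases}
\]
This function is continuous, and at every point it is touched from below by a smooth function with $Q>1$.

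\emph{Exhaustion.} For $R>2s_0$ the set $\Omega_R=\{U<R\}$ is smooth and bounded. Let $\tau\in[0,1]$, and let $v$ solve $Q[v]=\tau$ in $\Omega_R$ with $v=g_-(R)$ on $\partial\Omega_R$. The function $v-u_-$ has no interior minimum, so $u_-\le v\le g_-(R)$. Hence $|Dv|\le|Du_-|$ on $\partial\Omega_R$. The derivatives of $v$ satisfy the maximum principle, since the equation involves neither $x$ nor $v$. Thus $v$ is bounded in $C^1(\overline\Omega_R)$, uniformly in $\tau$. By the Leray--Schauder theorem, in the form of \cite[Theorem 13.8]{GT}, such a bound implies that there is a solution $u_R$ for $\tau=1$.

Since $g_-(R)\le g_+(R)$, we have $u_-\le u_R\le u_+$. By Lemma \ref{lemgrad}, a subsequence of $u_R$ converges smoothly on compact sets, as $R\to\infty$, to an entire translator between $u_-$ and $u_+$. The estimate follows from the definition of $g_\pm$.
\end{proof}

Let now $\Sigma$ be any mean convex shrinker for $\phi_0,\psi_0$. Since $x\cdot\nu>0$, we have $\Sigma=\{d=1\}$, where $d$ is smooth, positive and positively $1$-homogeneous on $\R^N\setminus\{0\}$. We call $d$ the \emph{gauge} of $\Sigma$, and we extend functions on $\Sigma$ as $0$-homogeneous functions. Put
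\[
U_0=\frac{d^2}2,\qquad Q_0[U]=a_0(DU):D^2U .
\]
The quantity $Q_0[U]$ equals $|DU|\,\psi_0(\nu)H_{\phi_0}$, computed on the level sets of $U$. On $\Sigma$ we have $|DU_0|=1/(x\cdot\nu)$. So \eqref{shr} and homogeneity give $Q_0[U_0]=1$, and more generally $Q_0[g(U_0)]=g'(U_0)$ whenever $g'>0$.

Let $L$ be the linearization of $Q_0$ at $U_0$, and let $\cL\chi=(L\chi)|_\Sigma$ for $\chi\in C^\infty(\Sigma)$. By Lemma \ref{lema}, $\cL$ is an elliptic operator on $\Sigma$ with no term of order zero. Differentiating the last identity with respect to $g$, we get $L[g(U_0)]=g'(U_0)$ for every smooth $g$. Since $a_0(DU_0)DU_0=0$, the product rule gives
\begin{equation}\label{sep}
L(d^\alpha\chi)=d^{\alpha-2}(\cL\chi+\alpha\chi),\qquad L(\log d)=d^{-2}.
\end{equation}
By the maximum principle, the kernel of $\cL$ consists of the constants, and $1$ is not in the range of $\cL$. As $\cL$ has index zero, there are a unique $c_*\in\R$ and a unique $\chi_*\in C^\infty(\Sigma)$ with zero mean such that
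\begin{equation}\label{corr}
\cL\chi_*+c_*=-a_2(DU_0):D^2U_0\qquad\text{on }\Sigma .
\end{equation}

\begin{theorem}\label{thmlift}
Assume \eqref{reg}, and let $\Sigma$ be a mean convex shrinker for $\phi_0,\psi_0$. Let $\alpha\in(0,1)$ and $J\ge0$, and let $\chi_1,\dots,\chi_J\in C^\infty(\Sigma)$ satisfy $-\cL\chi_j=\alpha_j\chi_j$ with $0<\alpha_j\le\alpha$. For $\lambda\in\R^J$ set
\[
U_\lambda^*=\frac{d^2}2+\sum_{j=1}^J\lambda_jd^{\alpha_j}\chi_j+c_*\log d+\chi_* .
\]
Then there is a unique entire translator $u_\lambda$ such that $u_\lambda-U^*_\lambda\to0$ at infinity. Moreover, with $\ell=1+|\lambda|$ and $C$ independent of $\lambda$,
\begin{equation}\label{unif}
|u_\lambda-U^*_\lambda|\le C\ell^2d^{2\alpha-2}\qquad\text{where }d\ge C\ell^{1/(2-\alpha)} .
\end{equation}
\end{theorem}

\begin{proof}
Let $v=U^*_\lambda-U_0$. For $d\ge1$ we have $|D^iv|\le C_i\ell d^{\alpha-i}$. Put $\delta(x)=\ell d^{\alpha-2}$, and for a small $\delta_0>0$ let $d_0=(\ell/\delta_0)^{1/(2-\alpha)}$. In $\{d\ge d_0\}$ we have $\delta\le\delta_0$. Hence in this region $d^2/4\le U^*_\lambda\le d^2$, $|DU^*_\lambda|$ is comparable to $d$, and $D^2U^*_\lambda$ is bounded. By Taylor's formula and \eqref{a3},
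\[
Q[U^*_\lambda]=1+Lv+a_2(DU_0):D^2U_0+O\big(\delta^2+\delta d^{-2}+d^{-4}\big).
\]
The second and third terms cancel, by \eqref{sep} and \eqref{corr}. Since $d^{-2}\le\delta$, we obtain
\[
|Q[U^*_\lambda]-1|\le C\delta^2\le C\big(d_0^2/U^*_\lambda\big)^{2-\alpha}\qquad\text{in }\{d\ge d_0\}.
\]
Let $U$ be a continuous function which equals $U^*_\lambda$ in this region and is at most $d_0^2$ elsewhere. Lemma \ref{lembar} applies with $\gamma=1-\alpha$ and $s_0=Kd_0^2$, for constants $\Lambda$ and $K$ independent of $\lambda$. It gives both conclusions.
\end{proof}

By uniqueness, $u_\lambda$ is invariant under every orthogonal map of $\R^N$ which preserves $\phi$, $\psi$, $\Sigma$ and the functions $\chi_j$.

From now on $N\ge3$, and we assume that
\begin{equation}\label{sym}
\phi(p',s,t)\text{ and }\psi(p',s,t)\text{ depend only on }|p'|,\ |s|\text{ and }|t| .
\end{equation}
A function of $x$ is called \emph{axisymmetric} if it depends only on $r$ and $y$.

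\begin{lemma}\label{lemspec}
Let $\Sigma$ be the shrinker of Theorem \ref{thmshr}. There are nonzero axisymmetric functions $\chi_1,\dots,\chi_{2k}$ with $-\cL\chi_j=\alpha_j\chi_j$ and $0<\alpha_1<\dots<\alpha_{2k}<1$. The function $\chi_2$ is even in $y$, and can be chosen negative at the poles and positive on the equator $\{y=0\}$. Along a meridian, its only critical points are the poles and the equator, and they are nondegenerate.
\end{lemma}

\begin{proof}
Write $\cL=\Delta_{\mathfrak g}+X$, where $\mathfrak g$ is the metric defined by the principal symbol and $X$ is a smooth vector field. Both are invariant under $O(m)$. Thus $X$ is tangent to the meridians and is the gradient of a smooth axisymmetric function. So $\cL$ is self-adjoint for a smooth positive weight, and has discrete spectrum. On axisymmetric functions $\cL\chi=\varrho^{-1}(\varrho\chi')'$, where the derivatives are taken with respect to $\mathfrak g$-arclength on a meridian, and $\varrho$ is positive except at the poles.

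By Sturm's oscillation theorem \cite[Chapter 14]{We}, the axisymmetric eigenvalues $0=\alpha_0<\alpha_1<\cdots$ are simple, and $\chi_j$ has exactly $j$ zeros on a meridian. Differentiating $Q_0[U_0]=1$ in $y$ gives $L(d\,\partial_yd)=0$. By \eqref{sep}, $\partial_yd=\nu_y/(x\cdot\nu)$ is an eigenfunction with eigenvalue $1$. It has exactly $2k+1$ zeros, and therefore $\alpha_{2k+1}=1$.

Since $\alpha_2$ is simple and $\chi_2$ has two zeros, $\chi_2$ is even. Choose it negative at the poles. The function $\varrho\chi_2'$ vanishes at the lower pole and at the equator. Its derivative $-\alpha_2\varrho\chi_2$ changes sign once between them, from positive to negative. So $\chi_2'>0$ there. The critical points are nondegenerate because $\cL\chi_2\ne0$ at them.
\end{proof}

\begin{theorem}\label{thmnonconvex}
Let $N\ge3$ and $k\ge1$. Assume \eqref{reg}, \eqref{sym} and \eqref{close}, with $\epsilon$ as in Theorem \ref{thmshr}. Then there is a family of entire translators $u_\lambda$, $\lambda\in\R^{2k}$, no two of which have graphs differing by a translation, such that
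\[
u_\lambda(x)=\tfrac12d(x)^2+o(|x|)\qquad\text{as }|x|\to\infty,
\]
where $d$ is the gauge of a shrinker with $k$ necks. In particular, none of them is convex, and the sets $\{u_\lambda\le t\}$ are nonconvex for all large $t$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thmlift} with the eigenfunctions of Lemma \ref{lemspec}. The sets $(2t)^{-1/2}\{u_\lambda\le t\}$ converge in the Hausdorff distance to $\{d\le1\}$, which is not convex.

Suppose that $u_\lambda(x+x_0)-u_{\lambda'}(x)$ is constant. This function equals $x_0\cdot DU_0(x)+o(|x|)$, so $x_0\cdot\nu\equiv0$ on $\Sigma$, and $x_0=0$. Then $\sum_j(\lambda_j-\lambda'_j)d^{\alpha_j}\chi_j$ is bounded at infinity, and hence $\lambda=\lambda'$.
\end{proof}

\section{Bowl solitons with two tips}\label{sectips}

We keep the assumptions of Theorem \ref{thmnonconvex}, with $k=1$, and write $\chi=\chi_2$ and $\alpha=\alpha_2$. For $\lambda\ge0$, let $u_\lambda$ be the translator of Theorem \ref{thmlift} corresponding to
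\[
U^*_\lambda=\tfrac12d^2+\lambda d^\alpha\chi+c_*\log d+\chi_*,
\]
and let $v_\lambda=u_\lambda-u_\lambda(0)$. These functions are axisymmetric and even in $y$. We regard axisymmetric functions as functions on the half-plane $\Pi=\{(r,y):r\ge0\}$, and we set $S_R=\Pi\cap\{d=R\}$.

The following lemma replaces the usual count of nodal lines. It needs no information on derivatives.

\begin{lemma}\label{lemrado}
Let $W$ be the difference of two axisymmetric entire translators.
\begin{enumerate}
\item If a closed curve in $\Pi$ has nonzero winding number about a point, then the value of $W$ at that point is at least the minimum of $W$ on the curve.
\item Suppose that $|W-W_0|\le\delta$ on $S_R$, where $W_0$ is a function on $S_R$ with connected superlevel sets. Then, for every $t\in\R$, any two points of $\Pi\cap\{d\le R\}$ at which $W>t+\delta$ are joined by a path in $\Pi\cap\{W>t-\delta\}$.
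\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the point lies in a bounded component of the complement of the curve in the $(r,y)$-plane. This component is contained in $\Pi$. We rotate it about the axis and apply the minimum principle.

In (2), every component of $\{W>t+\delta\}$ in $\Pi\cap\{d\le R\}$ meets $S_R$, by the maximum principle. So the two points are joined, within this set, to two points of $S_R$ where $W_0>t$. On the arc of $S_R$ between the latter we have $W_0>t$, hence $W>t-\delta$.
\end{proof}

\begin{lemma}\label{lemmono}
For every $\lambda>0$ we have $\partial_ru_\lambda\ge0$ in $\Pi$, and $v_\lambda(r,0)\ge v_0(r,0)$ for all $r\ge0$.
\end{lemma}

\begin{proof}
Since $\nu_r\ge cr$ on $\Sigma$, we have $\partial_r(d^2/2)\ge cr$. The other terms of $U^*_\lambda$ are smooth and axisymmetric, so their radial derivatives are $O(rd^{\alpha-2})$. Hence $\partial_rU^*_\lambda\ge0$ outside a compact set. For $t>0$, consider
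\[
u_\lambda(x)-u_\lambda(2t-x_1,x_2,\dots,x_N)\qquad\text{in }\{x_1>t\}.
\]
This is a difference of translators. It vanishes on $\{x_1=t\}$ and has nonnegative lower limit at infinity. So it is nonnegative, and $\partial_1u_\lambda\ge0$ on $\{x_1=t\}$. This proves the first assertion.

Let $W=v_\lambda-v_0$, and suppose that $W(r_1,0)=-3\delta<0$. We have $W(0,0)=0$. Since $\chi>0$ on the equator, $W(r_2,0)>0$ for some $r_2>r_1$. For large $R$, $W$ differs on $S_R$ by at most $\delta$ from $\lambda R^\alpha\chi+\text{const}$, which has connected superlevel sets. By Lemma \ref{lemrado}(2) there is a path from $(0,0)$ to $(r_2,0)$ along which $W>-3\delta$. As $W$ is even in $y$, we may take the path in $\{y\ge0\}$. Together with its reflection it forms a closed curve which winds once about $(r_1,0)$. This contradicts Lemma \ref{lemrado}(1).
\end{proof}

\begin{theorem}\label{thmtips}
For all sufficiently large $\lambda$,
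\[
\min_{\R^N}u_\lambda<u_\lambda(0)=\min_{\{y=0\}}u_\lambda .
\]
In particular, the entire translator $u_\lambda$ attains its minimum at two distinct points $(0,\pm y_\lambda)$ of the axis, and its sublevel set $\{u_\lambda<u_\lambda(0)\}$ is disconnected.
\end{theorem}

\begin{proof}
The equality follows from Lemma \ref{lemmono}. Given the inequality, the last sentence follows from the same lemma and from evenness in $y$. Suppose that the inequality fails along a sequence $\lambda\to\infty$, so that $v_\lambda\ge0$ in $\R^N$. In the rest of the proof, $\lambda$ and $\lambda'$ belong to this sequence.

\smallskip
\emph{Step 1: $\partial_y^2v_\lambda$ vanishes on $\{y=0\}$ at a bounded distance from the origin.}
Let $Q'$ be the operator \eqref{trans} in $\R^m$ associated with the norms $\phi(p',0,t)$ and $\psi(p',0,t)$. With $f$ and $g$ as in Section \ref{secshr}, the sphere of radius $\rho_c=\sqrt{(m-1)f(0)g(0)}$ is a shrinker for their horizontal restrictions. By Theorem \ref{thmlift}, there is a radial entire solution $B$ of $Q'[B]=1$ with $B(r)=r^2/(2\rho_c^2)+O(\log r)$. We normalize it by $B(0)=0$.

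The shrinker $\Sigma$ has its neck at $y=0$, so $\eta'(0)>0$ in \eqref{ode}. This means that $\rho(0)<\rho_c$. Since $v_0(r,0)=r^2/(2\rho(0)^2)+O(\log r)$, Lemma \ref{lemmono} gives an $R_0$, independent of $\lambda$, such that
\begin{equation}\label{above}
v_\lambda(r,0)\ge v_0(r,0)>B(r)\qquad\text{for }r\ge R_0 .
\end{equation}
On $\{y=0\}$, by evenness, the equation reads
\begin{equation}\label{slice}
Q'[v_\lambda(\cdot,0)]+a_{NN}(Dv_\lambda)\,\partial_y^2v_\lambda=1 .
\end{equation}
The origin is a minimum point, so $\partial^2_yv_\lambda(0)\ge0$. Let $r_\lambda$ be the supremum of those $r$ for which $\partial_y^2v_\lambda\ge0$ on $[0,r]\times\{0\}$. By \eqref{slice}, the radial function $v_\lambda(\cdot,0)-B$ satisfies the minimum principle on balls of radius less than $r_\lambda$. Hence $v_\lambda(r,0)\le B(r)$ for $r<r_\lambda$. By \eqref{above} we conclude that
\[
r_\lambda\le R_0,\qquad \partial_y^2v_\lambda(r_\lambda,0)=0,\qquad v_\lambda(r,0)\le B(r)\ \text{ for }r\le r_\lambda .
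\]

\smallskip
\emph{Step 2: the limit.}
In Lemma \ref{lemgrad} we may take $\Gamma$ continuous, with $\Gamma(t)\ge1+t^2$. Then the functions $\int_0^{v_\lambda}dt/\Gamma(t)$ are uniformly bounded and $1$-Lipschitz. Along a subsequence, $v_\lambda$ therefore converges to a continuous function $v:\R^N\to[0,\infty]$. The convergence is smooth on compact subsets of the open set $\{v<\infty\}$. We may also assume that $r_\lambda\to r_*$. The component $D$ of $\{v<\infty\}$ which contains the origin also contains $P_*=(r_*,0)$.

The function $Z=\partial_yv$ is odd in $y$. It solves in $D$ the linearization of \eqref{trans}, which is an elliptic equation with smooth coefficients. Moreover $Z(P_*)=0$ and $DZ(P_*)=0$.

We claim that $Z\not\equiv0$ in $D$. Otherwise, by \eqref{slice}, $v(\cdot,0)$ is a radial solution of $Q'=1$ on the largest ball centred at the origin on which it is finite. By the maximum principle it equals $B$ there. By continuity this ball is all of $\R^m$, which contradicts \eqref{above}.

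By Aronszajn's strong unique continuation theorem \cite{Ar}, $Z$ vanishes at $P_*$ to a finite order $l\ge2$. Its leading Taylor polynomial $T$ satisfies $a(Dv(P_*)):D^2T=0$. If $r_*>0$, then $T$ is a harmonic polynomial in suitable linear coordinates of the $(r,y)$-plane, and has alternating signs on $2l\ge4$ sectors. If $r_*=0$, then after a dilation of $y$, $T$ is an axisymmetric harmonic polynomial in $\R^N$. It is odd in $y$, so $l\ge3$. Its restriction to the unit sphere is a Gegenbauer polynomial with $l$ simple zeros, so $T$ has alternating signs on $l+1\ge4$ sectors of $\Pi$.

In both cases there are four short segments $P_*P_1,\dots,P_*P_4$ in $\Pi\cap D$, of the same length and in angular order, along which $Z$ has the signs $+,-,+,-$ away from $P_*$. Choose $\kappa>0$ with $|Z(P_i)|>3\kappa$ for all $i$. Then choose a small $\tau>0$ such that $|Z|<\kappa$ within distance $\tau$ of $P_*$.

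Let $\gamma_+$ be the path which runs from $P_1$ along the first segment to distance $\tau$ from $P_*$, then along a circular arc across the second segment, and then along the third segment to $P_3$. Define $\gamma_-$ from $P_2$ to $P_4$ in the same way, using a circular arc of radius $\tau/2$ across the direction of $P_3$. These two paths meet exactly once, and they cross transversally. Moreover
\begin{equation}\label{cross}
Z>-\kappa\text{ on }\gamma_+,\qquad Z<\kappa\text{ on }\gamma_-,\qquad Z>3\kappa\text{ at }P_1,P_3,\qquad Z<-3\kappa\text{ at }P_2,P_4 .
\end{equation}

\smallskip
\emph{Step 3: a contradiction at a large scale.}
For $\theta\in(0,1)$ and $\lambda'\ge2\lambda$, let
\[
W(x)=v_{\lambda'}(x+\theta e_N)-v_\lambda(x).
\]
If $\theta$ is small, and $\lambda$ is large depending on $\theta$, then \eqref{cross} holds with $W/\theta$ in place of $Z$.

Let $K$ be a large constant, to be fixed independently of $\theta,\lambda,\lambda'$, and define $R$ by
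\[
\lambda'R^{\alpha-1}=K\theta .
\]
For fixed $K$ and $\theta$, we have $R/(\lambda')^{1/(2-\alpha)}\to\infty$ as $\lambda'\to\infty$. So for $\lambda$ large, the set $\{d<R\}$ contains $\gamma_\pm$, and \eqref{unif} applies near $S_R$ to both $u_\lambda$ and $u_{\lambda'}$. It gives
\begin{equation}\label{err}
|W-W_0|\le C(\lambda')^2R^{2\alpha-2}=CK^2\theta^2\qquad\text{on }S_R,
\end{equation}
where $W_0(x)=U^*_{\lambda'}(x+\theta e_N)-U^*_\lambda(x)+u_\lambda(0)-u_{\lambda'}(0)$. For $x\in\Sigma$ we have
\[
W_0(Rx)=(\lambda'-\lambda)R^\alpha\chi(x)+\big[U^*_{\lambda'}(Rx+\theta e_N)-U^*_{\lambda'}(Rx)\big]+\text{const}.
\]
Near $S_R$ we have $|D^iU^*_{\lambda'}|\le CR^{2-i}$ for $i\le3$. So the bracket has norm at most $C\theta R$ in $C^2(\Sigma)$. On the other hand $(\lambda'-\lambda)R^\alpha\ge K\theta R/2$. Up to a positive factor and an additive constant, $W_0(R\,\cdot)$ is therefore an axisymmetric function within $C/K$ of $\chi$ in $C^2(\Sigma)$.

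By Lemma \ref{lemspec} we can fix $K$ so large that every such function first increases and then decreases along a meridian. Then $W_0$ has connected superlevel sets on $S_R$. Next we fix $\theta$ so small that, in addition, $CK^2\theta\le\kappa$ in \eqref{err}. Finally we fix $\lambda$ large and $\lambda'\ge2\lambda$.

By Lemma \ref{lemrado}(2), with $\delta=\kappa\theta$ and $t=2\kappa\theta$, there is a path from $P_3$ to $P_1$ along which $W>\kappa\theta$. This path does not meet $\gamma_-$. Together with $\gamma_+$ it forms a closed curve on which $W>-\kappa\theta$, and which crosses $\gamma_-$ exactly once. The winding numbers of this curve about $P_2$ and $P_4$ thus differ by one, and one of them is nonzero. But $W<-3\kappa\theta$ at both points, which contradicts Lemma \ref{lemrado}(1).
\end{proof}

\begin{remark}\label{remmob}
The mobility can be prescribed. Let $\tilde\psi$ be any smooth norm satisfying \eqref{sym}, for instance the Euclidean one. The flow depends only on the product of mobility and curvature, so we may assume that $\tilde\psi(e_1)=1$. For large $K$, the norm $\psi(p',s,t)=\tilde\psi(p',s/K,t)$ satisfies the second line of \eqref{close}. Let $\phi$ be the norm \eqref{example}, and put $\tilde\phi(p',s,t)=\phi(p',Ks,t)$. The map $(x',y)\mapsto(x',Ky)$ takes the shrinkers and translators of $(\phi,\psi)$ to those of $(\tilde\phi,\tilde\psi)$. Hence the flow with mobility $\tilde\psi$ and the analytic surface tension $\tilde\phi$ also has mean convex shrinkers with $k$ necks, nonconvex entire translators, and entire translators with two tips.
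\end{remark}

\end{document}
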